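\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\qi}{\operatorname{QI}}
\newcommand{\qm}{\operatorname{QM}}
\newcommand{\tri}{\operatorname{Tri}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}
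\newcommand{\homeo}{\operatorname{Homeo}}
\newcommand{\cat}{\operatorname{CAT}}

\begin{document}

\title[Groups of attained conformal dimension]{Groups quasi-isometric to hyperbolic groups of attained conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a rigidity theorem for every hyperbolic group whose boundary attains an Ahlfors regular conformal dimension greater than one. Either the group acts geometrically on a rank one symmetric space, or all of its quasi-isometries are realized by automorphisms of one locally finite graph. In both cases the whole quasi-isometry class acts geometrically on a single space.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Overview}
One form of Gromov's rigidity problem asks for a geometric model of the groups quasi-isometric to a given group $G$. Huang and Kleiner \cite{HuK} solved it for noncyclic right-angled Artin groups with finite outer automorphism group. Each group in such a class acts geometrically on a $\cat(0)$ cube complex lying over the Davis building. The complex has to vary with the group: they also show that two members of the class need not be lattices in a common locally compact group.

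Their starting point is that quasi-isometries preserve flats. Suppose the infinite cyclic vertex groups are replaced by finite ones, and the defining graph has no induced square. The graph product is then hyperbolic, and this starting point is gone. For hyperbolic groups in general the problem is open. Here we solve it under the analytic hypothesis that underlies the theorems of Mostow, Pansu and Bourdon--Pajot, namely that the conformal dimension of the boundary is attained. The outcome is more rigid than for right-angled Artin groups, since one model serves the entire class.

\subsection*{Background}
Let $H$ be a finitely generated group quasi-isometric to a hyperbolic group $G$. The main results on common models are the following.
\begin{enumerate}[label=(\roman*)]
\item If $G$ is a uniform lattice in a real hyperbolic space of dimension at least $3$, or in a complex hyperbolic space, then $H$ acts geometrically on the same space \cite{Sul,Tuk,Chow}.
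\item If $G$ is a uniform lattice in a quaternionic hyperbolic space or in the Cayley plane, then every quasi-isometry is at finite distance from an isometry \cite{Pan}.
\item The conclusion of (ii) also holds for thick Fuchsian buildings \cite{BP00,Xie}, and for some groups whose boundary has very few homeomorphisms \cite{KK}.
\item There are virtually free groups \cite{MSW} and one-ended hyperbolic groups \cite{SW} that are quasi-isometric but have no common model.
\end{enumerate}
The positive results use explicit knowledge of the boundary: a nilpotent group structure, a system of walls, or special topology.

Bonk and Kleiner \cite{BK05} showed that a boundary which attains a conformal dimension greater than one is a Loewner space. The quasiconformal theory of Heinonen and Koskela \cite{HeK} and Cheeger's differentiation theory \cite{Ch} are therefore available. Kleiner \cite{K} proposed using Cheeger's cotangent bundle to extend rigidity to all such groups, and announced theorems of Mostow type on that basis. This is the earlier work closest to ours. The invariant conformal structure and the conformal group of Section \ref{sec_structures} belong to that circle of ideas, as does the case in which the cotangent bundle has rank one. Our task is to control \emph{all} quasi-isometries when nothing is known about the rank of the bundle.

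\subsection*{The setup}
Let $G$ be a nonelementary hyperbolic group. A compact metric space is \emph{Ahlfors $Q$-regular} if balls of radius $r$ at most its diameter have Hausdorff $Q$-measure comparable to $r^Q$. The \emph{conformal dimension} of $G$ is the infimum of the numbers $Q$ for which $\partial G$ carries an Ahlfors $Q$-regular metric quasisymmetric to a visual metric. It is \emph{attained} if the infimum is a minimum.

We write $\qi(G)$ for the group of quasi-isometries of $G$ modulo finite distance. It is \emph{uniform} if all of its elements have representatives with the same constants. An isometric action is \emph{geometric} if it is proper and cocompact.

\subsection*{Rigidity and flexibility}
Two kinds of exceptions must be allowed for. Real and complex hyperbolic spaces attain their conformal dimension and have nonuniform quasi-isometry groups. So does the hyperbolic plane, whose conformal dimension is $1$, and groups with cut pairs in their boundary, as in (iv), are flexible as well. The assumption that a dimension greater than one is attained rules out the second kind. We show that the first kind accounts for all remaining flexibility.

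\subsection*{The main results}

\begin{theorem}\label{thm_main}
Let $G$ be a hyperbolic group whose conformal dimension is attained and greater than $1$. Then one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $G$ acts geometrically on a rank one symmetric space of noncompact type, of dimension at least $3$.
\item $\qi(G)$ is a totally disconnected locally compact group which contains the image of $G$ as a uniform lattice. It acts geometrically on a connected locally finite graph $X$, and every $(L,A)$-quasi-isometry of $X$ is within distance $D(L,A)$ of an automorphism.
\end{enumerate}
In particular, $\qi(G)$ is uniform unless $G$ acts geometrically on a real or complex hyperbolic space.
\end{theorem}

There is no assumption on the topology of the boundary or on the rank of its cotangent bundle. We use no Poincar\'e inequality beyond the one that attainment provides.

\begin{theorem}\label{thm_model}
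Let $G$ be as in Theorem \ref{thm_main}. There is a proper geodesic space $X$, either a symmetric space or a graph, such that a finitely generated group is quasi-isometric to $G$ if and only if it acts geometrically on $X$. In case (b), every quasi-action of every group on $G$ is quasiconjugate to an action on $X$ by automorphisms.
\end{theorem}

\begin{corollary}\label{cor_invariants}
Let $G$ be as in Theorem \ref{thm_main}, and let $H$ be a finitely generated group quasi-isometric to $G$. Then $G$ and $H$ are measure equivalent and have proportional $\ell^2$-Betti numbers. If one of them has property (T), or the Haagerup property, then so does the other. In particular, if $G$ acts geometrically on a $\cat(0)$ cube complex, then $H$ does not have property (T).
\end{corollary}

The last assertion settles, for these groups, a question of Niblo, Sageev and Wise recorded in \cite[Question 1.5]{FFG}.

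\subsection*{Further results}
The proof gives two statements about the boundary that may be useful elsewhere.
\begin{enumerate}[label=(\alph*)]
\item The action of $G$ on the cotangent bundle is transitive on directions, in the sense of Theorem \ref{thm_transitive}. It follows that $G$ preserves only one conformal structure, up to a constant, and no measurable finite family of proper nonzero subspaces. This extends Sullivan's theorem on invariant line fields \cite{Sul}, in the cocompact case, to all Loewner boundaries.
\item Outside the symmetric case there is a gap in the possible distortions: a map that is close enough to being conformal is conformal (Proposition \ref{prop_gap}).
\end{enumerate}
Also, in case (b) of Theorem \ref{thm_main} the group $G$ is strongly quasi-isometrically rigid in the sense of Cashen and Martin. This answers \cite[Question 1]{CM} for such groups.

\subsection*{Open questions}
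Our hypothesis is a real restriction, and we do not settle the problem for all hyperbolic groups. Some groups fail to attain their conformal dimension \cite{BP03}. The standard examples that attain it are the rank one lattices and the lattices in right-angled Fuchsian buildings \cite{BP99}. We construct no new ones.

\begin{question}
Does Theorem \ref{thm_main} hold when $\partial G$ only has the combinatorial Loewner property of \cite{BouK}? Does it hold whenever $\partial G$ is connected and has no local cut points?
\end{question}

A positive answer to the second part would make property (T) a quasi-isometry invariant among hyperbolic groups. The step of our proof that depends most heavily on attainment is Lemma \ref{lem_zoom}(3).

\subsection*{Discussion of the proofs}
Let $Z=\partial G$. Following Sullivan and Tukia, we choose a $G$-invariant Euclidean norm on the cotangent bundle of $Z$. The maps that preserve it form a locally compact group $\C$. This is either a rank one Lie group, which gives case (a), or totally disconnected. In the second case we must show that every quasi-M\"obius map $f$ belongs to $\C$.

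A nearly conformal map is close to an element of $\C$ at every location and scale. When $\C$ is totally disconnected, these approximations fit together into an automorphism of a graph. This produces the gap mentioned above, and a blow-up argument turns it into a pointwise statement. At almost every point, the norms obtained by pulling back under the maps $fg$, $g\in G$, therefore form a finite set.

The main difficulty is to show that such a finite set of norms must be trivial. On the round sphere one would use the explicit form of an inversion, and we have no such formula. Instead we blow up a chart to get a conformal harmonic map $U\colon Z\setminus\{\xi\}\to\R^d$. Translating it by an element of $G$ gives a second such map $V$, with a different pole. Take any component $P$ of $U$ and any component $R$ of $V$. Each of these functions is continuous at the pole of the other, and this forces the image of $(P,R)$ in the plane to have a fold. The Euler--Lagrange equations then show that $dP$ and $dR$ are nearly parallel on a set of positive measure. Since $P$ and $R$ were arbitrary, the transition matrices between $dU$ and $dV$ can carry any direction to any other. The computation at the fold is a version of the usual proof of the comparison principle for $Q$-harmonic functions.

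\subsection*{Organization of the paper}
Section \ref{sec_notation} lists notation, and Section \ref{sec_prelim} states the results that we quote. Section \ref{sec_structures} introduces conformal structures and the group $\C$. Section \ref{sec_blowup} treats blow-ups. The transitivity theorem is proved in Section \ref{sec_transitive}, and the gap in Section \ref{sec_gap}. The main theorems are deduced in Section \ref{sec_proof}.

\section{Index of notation}\label{sec_notation}
\begin{itemize}
\item $Z$, $Q$, $\mu$: the boundary of $G$, its dimension, and its Hausdorff measure (Section \ref{sub_boundary}).
\item $\qm(Z)$, $\tri(Z)$: the quasi-M\"obius group, and the space of triples of distinct points (Section \ref{sub_boundary}).
\item $\D(O)$, $\D_c(O)$: continuous Sobolev functions on an open set $O$, and those with compact support (Section \ref{sub_loewner}).
\item $T^*Z$, $\LL$: the cotangent bundle, and a countable family of Lipschitz functions that generates it (Section \ref{sub_loewner}).
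\item $f^*$, $J_f$: the action of $f$ on covectors, and its Jacobian (Section \ref{sub_qm}).
\item $f^\sharp\si$, $\E_\si$: the pullback of a structure $\si$, and its energy (Definition \ref{def_structure}).
\item $\si_0=|\cdot|$, $K_f$, $\C$: the invariant structure, the distortion of $f$, and the conformal group (Section \ref{sec_structures}).
\end{itemize}

\section{Preliminaries}\label{sec_prelim}

\subsection{The boundary}\label{sub_boundary}
From now on $G$ satisfies the hypothesis of Theorem \ref{thm_main}. We let $Z$ be $\partial G$ with an Ahlfors $Q$-regular metric that realizes the conformal dimension $Q>1$, and we let $\mu$ be Hausdorff $Q$-measure.

The cross-ratio of four distinct points is
\[
[z_1,z_2,z_3,z_4]=\frac{d(z_1,z_3)\,d(z_2,z_4)}{d(z_1,z_4)\,d(z_2,z_3)}.
\]
Let $\theta$ be a homeomorphism of $[0,\infty)$. A homeomorphism of $Z$ is \emph{$\theta$-quasi-M\"obius} if it sends quadruples of cross-ratio $t$ to quadruples of cross-ratio at most $\theta(t)$. Such maps form a group $\qm(Z)$. A subset of $\qm(Z)$ is \emph{uniform} if one $\theta$ works for all of its members.

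The following facts are standard; see \cite{Pau,Vai}.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} Boundary extension is an isomorphism $\qi(G)\to\qm(Z)$. A set of quasi-isometries has representatives with common constants if and only if its image is uniform. The action of $G$ on $Z$ is uniform, has finite kernel and has no global fixed point. The induced action on $\tri(Z)$ is proper and cocompact.
\item\label{B2} Call a uniform sequence in $\qm(Z)$ \emph{normalized} if it carries a fixed triple into a compact subset of $\tri(Z)$. A normalized sequence is uniformly quasisymmetric. It has a subsequence which converges uniformly, together with its inverses, to an element of $\qm(Z)$. Every uniform sequence can be normalized by postcomposing with elements of $G$.
\item\label{B3} Say that a sequence of triples tends to $z\in Z$ if the distances from $z$ to the two nearest entries tend to $0$. Let $(\tau_n)$ be a precompact sequence in $\tri(Z)$. Then $g_n\in G$ tends to $z$ if and only if $g_n\tau_n$ tends to $z$.
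\end{enumerate}

\subsection{Analysis on the boundary}\label{sub_loewner}
By \cite[Theorem 1.3]{BK05}, $Z$ is a $Q$-Loewner space. It is therefore quasiconvex and linearly locally connected, and it supports a $(1,Q)$-Poincar\'e inequality \cite{HeK}. In particular, any two points can be joined by a continuum that avoids a given third point. By \cite{KZ}, $Z$ also supports a $(1,p)$-Poincar\'e inequality for some $p<Q$.

For an open set $O\subset Z$, let $\D(O)$ be the space of continuous functions in the Newton--Sobolev class $N^{1,Q}_{loc}(O)$. Let $\D_c(O)$ consist of those with compact support, extended by zero. We use Cheeger's theory in the following form; see \cite{Ch} and \cite{HKST15}.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} There is a measurable vector bundle $T^*Z$ whose fibers are normed spaces of positive and uniformly bounded dimension. Each $u\in\D(O)$ has a differential $du\in L^Q_{loc}(T^*Z|_O)$, and $\|du\|$ is its minimal weak upper gradient. The operator $d$ is linear. It obeys the chain rule for $C^1$ functions of several variables and for truncations, and $du=0$ almost everywhere on each level set of $u$.
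\item\label{L2} There is a countable rational vector space $\LL$ of Lipschitz functions whose differentials are dense in almost every fiber.
\item\label{L3} Suppose $u_n\in\D(O)$ converges locally uniformly to $u$, and $du_n$ is bounded in $L^Q_{loc}$. Then $u\in\D(O)$, and $du_n\to du$ weakly in $L^Q_{loc}$.
\item\label{L4} For disjoint nondegenerate continua $E,F\subset Z$, consider the infimum of $\int\|du\|^Q\,d\mu$ over all $u\in\D(Z)$ equal to $0$ on $E$ and to $1$ on $F$. This infimum is finite. It is bounded below by a positive decreasing function of the relative distance $\dist(E,F)/\min(\diam E,\diam F)$. It tends to $0$ uniformly as the relative distance tends to infinity.
\end{enumerate}

\subsection{Quasi-M\"obius maps}\label{sub_qm}
We need three facts about their regularity.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} A $\theta$-quasi-M\"obius map $f$ and its inverse preserve null sets. Let $J_f$ be the density of the measure $A\mapsto\mu(fA)$. Composition with $f$ maps $\D(fO)$ to $\D(O)$. For almost every $x$ there is a linear isomorphism $f^*\colon T^*_{fx}Z\to T^*_xZ$ such that $d(u\circ f)=f^*du$ and
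\begin{equation}\label{eq_qc}
C^{-1}J_f(x)^{1/Q}\|\omega\|\le\|f^*\omega\|\le CJ_f(x)^{1/Q}\|\omega\|.
\end{equation}
Here $C$ depends only on $\theta$ and $Z$.
\item\label{M2} Conversely, the maps in $\qm(Z)$ that satisfy \eqref{eq_qc} with a given $C$ form a uniform set.
\item\label{M3} There is a constant $\Lambda=\Lambda(Z)$ with the following property. Suppose $f$ is $\theta$-quasi-M\"obius, $B$ is a ball, and $f$ is $\theta$-quasisymmetric on $\Lambda B$. Then for every measurable $E\subset B$,
\[
\frac{\mu(fE)}{\mu(fB)}\le C\left(\frac{\mu(E)}{\mu(B)}\right)^{\alpha},
\]
where $C,\alpha>0$ depend only on $\theta$ and $Z$.
\end{enumerate}

For \ref{M1} see \cite[\S\S9--10]{HKST01}. The statement is local, and a quasi-M\"obius map is locally quasisymmetric with controlled distortion.

Fact \ref{M2} is the usual consequence of \ref{L4}. Four points of small cross-ratio lie in two continua of large relative distance. By \eqref{eq_qc} and \ref{L4}, the images of these continua also have large relative distance, so the image cross-ratio is small. On a connected doubling space, this property of $f$ and $f^{-1}$ implies that $f$ is quasi-M\"obius, quantitatively \cite[\S\S2--3]{BK02}.

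Fact \ref{M3} is \cite[Theorem 7.11]{HeK}, which applies because of \cite{KZ}. Its proof is local. On each sub-ball $B'$, apply the $(1,p)$-Poincar\'e inequality to the distance from $f(\cdot)$ to the image of the center of $B'$. This gives a weak reverse H\"older inequality for $J_f^{1/Q}$, and Gehring's lemma gives the estimate.

\section{Conformal structures}\label{sec_structures}

\subsection{The invariant structure}

\begin{definition}\label{def_structure}
A \emph{structure} is a measurable family $\si$ of Euclidean norms on the fibers of $T^*Z$, uniformly comparable to $\|\cdot\|$. We do not identify proportional structures. The \emph{energy} of $u$ on $A$ is
\[
\E_\si(u;A)=\int_A\si(du)^Q\,d\mu,
\]
and we omit $A$ when $A=Z$. The \emph{pullback} of $\si$ by $f\in\qm(Z)$ is defined by
\[
(f^\sharp\si)(f^*\omega)=J_f^{1/Q}\,\si(\omega).
\]
\end{definition}

By \ref{M1}, $f^\sharp\si$ is a structure. We have $(f_1f_2)^\sharp=f_2^\sharp f_1^\sharp$, and
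\begin{equation}\label{eq_change}
\E_{f^\sharp\si}(u\circ f;A)=\E_\si(u;fA).
\end{equation}

\begin{lemma}\label{lem_invariant}
Every countable uniform subgroup of $\qm(Z)$ preserves a structure.
\end{lemma}

\begin{proof}
The pullback formula makes sense for arbitrary norms. Take the pointwise supremum of $f^\sharp\|\cdot\|$ over the subgroup. This is an invariant norm, and it is comparable to $\|\cdot\|$ by \eqref{eq_qc}. Replace its unit ball in each fiber by the John ellipsoid. This operation is measurable and commutes with linear isomorphisms. It changes the norm by a bounded factor, because the fibers have bounded dimension.
\end{proof}

Fix a $G$-invariant structure $\si_0$. We write $|\cdot|$ for its norm, $\langle\cdot,\cdot\rangle$ for its inner product, and $\E$ for its energy. The \emph{distortion} $K_f(x)$ of $f\in\qm(Z)$ is the least $K\ge1$ such that
\[
K^{-1}\si_0\le f^\sharp\si_0\le K\si_0\quad\text{on }T_x^*Z.
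\]
We call $f$ \emph{$K$-conformal} if $K_f\le K$ almost everywhere, and \emph{conformal} if $K_f=1$ almost everywhere. The conformal maps form a group $\C$, which contains the image of $G$. For each $K$, the $K$-conformal maps form a uniform set by \ref{M2}. This set is stable under inversion and under composition with $\C$ on either side.

\begin{lemma}\label{lem_limit}
Let $(f_n)$ be a normalized sequence converging to $f$. Suppose that $a\si_0\le f_n^\sharp\si_0\le b\si_0$ outside sets $E_n$ with $\mu(E_n)\to0$, where $a,b>0$. Then $a\si_0\le f^\sharp\si_0\le b\si_0$ almost everywhere.
\end{lemma}

\begin{proof}
By \ref{B2} and \ref{M3}, $\mu(f_nE_n)\to0$. Let $u\in\LL$, and let $\varphi\ge0$ be continuous. The energy of $u\circ f_n$ on $E_n$ is at most a constant times $\mu(f_nE_n)$. So \ref{L3} and \eqref{eq_change} give
\begin{align*}
a^Q\int\varphi\,|d(u\circ f)|^Q
&\le\liminf_n\,a^Q\int\varphi\,|d(u\circ f_n)|^Q\\
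&\le\lim_n\int(\varphi\circ f_n^{-1})\,|du|^Q\\
&=\int\varphi\,(f^\sharp\si_0)\bigl(d(u\circ f)\bigr)^Q.
\end{align*}
Since $\varphi$ and $u$ are arbitrary, \ref{L2} gives the lower bound. The upper bound for $f_n$ says that $(f_n^{-1})^\sharp\si_0\ge b^{-1}\si_0$ outside $f_nE_n$. Applying the lower bound to the inverses finishes the proof.
\end{proof}

\subsection{The conformal group}
We give $\homeo(Z)$ the topology of uniform convergence.

\begin{proposition}\label{prop_dichotomy}
The group $\C$ is locally compact, and the image of $G$ is a uniform lattice in it. Either $\C$ is totally disconnected, or $G$ acts geometrically on a rank one symmetric space of noncompact type.
\end{proposition}

\begin{proof}
Fix a triple. By \ref{B2} and Lemma \ref{lem_limit}, the conformal maps that carry it into a given compact subset of $\tri(Z)$ form a compact set. So $\C$ is locally compact and acts properly on $\tri(Z)$. By \ref{B1}, the image of $G$ is discrete and cocompact in $\C$.

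Hence $\C$ is a compactly generated hyperbolic group. Since $\C$ is the product of the image of $G$ and a compact set, \ref{B3} also holds for sequences in $\C$. This identifies $\partial\C$ with $Z$ equivariantly. In particular $\C$ is of general type, meaning that it is nonelementary and fixes no boundary point.

Left translation by an element of a compact normal subgroup is at finite distance from the identity, so such an element acts trivially on $Z$. Thus $\C$ has no nontrivial compact normal subgroup.

By \cite[Proposition 5.10]{CCMT}, the quotient of a locally compact hyperbolic group of general type by its maximal compact normal subgroup is either totally disconnected, or a virtually connected adjoint simple Lie group of rank one. In the second case $\C$, and hence $G$, acts geometrically on the associated symmetric space.
\end{proof}

\begin{lemma}\label{lem_scalar}
If $f\in\qm(Z)$ and $f^\sharp\si_0=c\,\si_0$ for a constant $c$, then $c=1$.
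\end{lemma}

\begin{proof}
Suppose not. Replacing $f$ by its inverse if necessary, assume that $c<1$. Fix distinct points $z_1,z_2,z_3$. Choose $h_n\in G$ so that the maps $f_n=h_nf^n$ send these points to uniformly separated triples.

Let $\capa(E,F)$ be the infimum in \ref{L4}, computed with $\si_0$. For disjoint nondegenerate continua, \eqref{eq_change} gives
\[
\capa(f_nE,f_nF)=c^{nQ}\capa(E,F)\longrightarrow0.
\]
Since $Z$ is bounded, \ref{L4} implies that
\begin{equation}\label{eq_shrink}
\min(\diam f_nE,\diam f_nF)\longrightarrow0.
\end{equation}

Let $\gamma\colon[0,1]\to Z$ be a path from $z_1$ to $z_2$. Pass to a subsequence along which $\lim_n\diam f_n\gamma(I)$ exists for each dyadic interval $I$. This limit is positive for $I=[0,1]$. Whenever it is positive for $I$, it is positive for one half of $I$. We obtain nested intervals $I_k$ with positive limits, and the sets $\gamma(I_k)$ shrink to a point $z$.

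Two of the points $z_i$ differ from $z$. Join them by a continuum $E$ that avoids $z$. For large $k$, the continua $E$ and $\gamma(I_k)$ are disjoint and contradict \eqref{eq_shrink}.
\end{proof}

\section{Blow-ups}\label{sec_blowup}

\subsection{Zooming in with the group}

\begin{lemma}\label{lem_zoom}
For every $x\in Z$ there are radii $r_n\to0$, elements $g_n\in G$ and a point $\xi\in Z$ with the following properties, where $B_n=B(x,r_n)$.
\begin{enumerate}
\item For each compact $A\subset Z\setminus\{\xi\}$ there is $\lambda\ge 1$ such that $g_n^{-1}A\subset\lambda B_n$ for all large $n$.
\item For each $\lambda\ge1$, the restrictions $g_n|_{\lambda B_n}$ are uniformly quasisymmetric, and their images have diameters bounded away from $0$.
\item If $\mu(E_n\cap\lambda B_n)=o(r_n^Q)$ for every $\lambda$, then $\mu(g_nE_n)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any sequence $r_n\to0$. Choose a triple in $B_n$ whose mutual distances are comparable to $r_n$. Choose $g_n$ so that the images of these triples are uniformly separated.

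A quasi-M\"obius map between bounded spaces is quantitatively quasisymmetric if it sends one well separated triple to another \cite{Vai}. This gives (2). By \cite[Lemma 2.1(i)]{BK05}, the diameter of $g_n(Z\setminus\lambda B_n)$ is small when $\lambda$ and $n$ are large. Fix $y\ne x$, and pass to a subsequence along which $g_ny$ converges to a point $\xi$. This gives (1).

In the situation of (3), statements (1), (2) and \ref{M3} show that $\mu(A\cap g_nE_n)\to0$ for every compact $A\subset Z\setminus\{\xi\}$. Since $\mu(\{\xi\})=0$, statement (3) follows.
\end{proof}

\subsection{Blowing up functions}
The next lemma is Cheeger's asymptotic harmonicity \cite[Theorem 3.7]{Ch}. We include his argument, because we need it for an arbitrary structure.

\begin{lemma}\label{lem_minimal}
Let $\si$ be a structure and let $u$ be Lipschitz. Then for almost every $x$,
\begin{equation}\label{eq_minimal}
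\sup_{v\in\D_c(B(x,r))}\bigl(\E_\si(u)-\E_\si(u+v)\bigr)=o(r^Q)\qquad\text{as }r\to0.
\end{equation}
\end{lemma}

\begin{proof}
Otherwise there are $\eps>0$ and a set $A$ of outer measure $m>0$ with the following property. Each point of $A$ is the center of arbitrarily small balls $B$ that carry a function $v_B\in\D_c(B)$ with
\[
\E_\si(u+v_B)\le\E_\si(u)-\eps\mu(\overline B).
\]
On $B$, truncate $u+v_B$ to the interval between the minimum and the maximum of $u$ on $\overline B$. This does not raise the energy. So we may assume that $|v_B|$ is at most a constant times the radius of $B$.

Given $t>0$, the Vitali theorem provides finitely many such balls of radius less than $t$, with disjoint closures of total measure at least $m/2$. Put $u_t=u+\sum v_B$. Then $\E_\si(u_t)\le\E_\si(u)-\eps m/2$, and $u_t\to u$ uniformly as $t\to0$. This contradicts \ref{L3} and the weak lower semicontinuity of $\E_\si$.
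\end{proof}

A function $U\in\D(O)$ is \emph{harmonic} if it minimizes $\E$ under compactly supported perturbations. Equivalently,
\begin{equation}\label{eq_EL}
\int|dU|^{Q-2}\langle dU,dv\rangle\,d\mu=0\qquad\text{for all }v\in\D_c(O),
\end{equation}
where the integrand is taken to be $0$ wherever $dU=0$. A sequence $U_n\in\D(Z)$ is \emph{asymptotically harmonic} on $O$ if, for each compact $A\subset O$, the energies $\E(U_n;A)$ are bounded and
\[
\sup\{\E(U_n)-\E(U_n+v)\mid v\in\D(Z)\text{ supported in }A\}\longrightarrow0.
\]

\begin{lemma}\label{lem_strong}
Suppose $(U_n)$ is asymptotically harmonic on $O$ and converges locally uniformly on $O$ to $U$. Then $dU_n\to dU$ strongly in $L^Q_{loc}$ on $O$, and $U$ is harmonic.
\end{lemma}

\begin{proof}
By \ref{L3}, $U\in\D(O)$ and the convergence holds weakly. Let $\varphi\colon Z\to[0,1]$ be Lipschitz with compact support in $O$. Put $v_n=\varphi\,(U-U_n)$, so that
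\[
d(U_n+v_n)=(1-\varphi)\,dU_n+\varphi\,dU+(U-U_n)\,d\varphi.
\]
The last term tends to $0$ in $L^Q$. Convexity and asymptotic harmonicity therefore give
\[
\limsup_n\int\varphi\,|dU_n|^Q\le\int\varphi\,|dU|^Q.
\]
The space of $L^Q$ sections for the measure $\varphi\mu$ is uniformly convex, so the convergence is strong. Passing to the limit in $\E(U_n)\le\E(U_n+v)+o(1)$, with all integrals restricted to the support of $v$, shows that $U$ is harmonic.
\end{proof}

We call $x$ \emph{good} for a structure $\si$ if, for every $u\in\LL$, it satisfies \eqref{eq_minimal} and is a Lebesgue point of $\si(du)^Q$. Almost every point is good.

\begin{proposition}\label{prop_function}
Let $x$ be good for $\si_0$, and take $r_n$, $g_n$, $\xi$ from Lemma \ref{lem_zoom}. After passing to a subsequence, the following holds for every $u\in\LL$. The functions
\[
U_n=\frac{u\circ g_n^{-1}-u(x)}{r_n}
\]
converge locally uniformly on $Z\setminus\{\xi\}$ to a harmonic function $U$, and $dU_n\to dU$ strongly in $L^Q_{loc}$ there. If $du(x)\ne0$, then $dU\ne0$ almost everywhere.
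\end{proposition}

\begin{proof}
By parts (1) and (2) of Lemma \ref{lem_zoom}, the $U_n$ are bounded and equicontinuous on compact subsets of $Z\setminus\{\xi\}$. A diagonal subsequence therefore converges for all $u\in\LL$. Since $\si_0$ is $G$-invariant,
\begin{equation}\label{eq_rescale}
\E(U_n;A)=r_n^{-Q}\,\E(u;g_n^{-1}A).
\end{equation}
The same identity holds for perturbations of $U_n$. So Lemma \ref{lem_zoom}(1) and \eqref{eq_minimal} show that $(U_n)$ is asymptotically harmonic, and Lemma \ref{lem_strong} applies.

Suppose that $du(x)\neq0$ and that $dU=0$ on a compact set $A\subset Z\setminus\{\xi\}$. Then both sides of \eqref{eq_rescale} tend to $0$. Since $x$ is a Lebesgue point of $|du|^Q$, it follows that $\mu(g_n^{-1}A)=o(r_n^Q)$. Lemma \ref{lem_zoom}(3) now gives $\mu(A)=0$.
\end{proof}

\subsection{Blowing up maps}

\begin{proposition}\label{prop_map}
Let $f\in\qm(Z)$. For almost every $x$ there is $F\in\qm(Z)$ with the following properties.
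\begin{enumerate}
\item Let $a,b>0$. If $a\si_0\le f^\sharp\si_0\le b\si_0$ on a set that has density one at $x$, then $a\si_0\le F^\sharp\si_0\le b\si_0$ almost everywhere.
\item If $K_f(x)>1$, then $F$ is not conformal.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\si=f^\sharp\si_0$. Let $x$ be good for both $\si_0$ and $\si$, and suppose that the differentials of $\LL$ are dense in $T^*_xZ$. Take $r_n,g_n,\xi$ as in Proposition \ref{prop_function}. Choose $h_n\in G$ so that the sequence $F_n=h_nfg_n^{-1}$ is normalized. Let $F$ be a subsequential limit. We have
\[
F_n^\sharp\si_0=(g_n^{-1})^\sharp\si.
\]
Statement (1) follows from this formula, Lemma \ref{lem_zoom}(3) and Lemma \ref{lem_limit}.

For (2), choose $u\in\LL$ with $du(x)\ne0$ and $\si(du(x))=t\,|du(x)|$, where $t\ne1$. Let $U_n\to U$ be as in Proposition \ref{prop_function}, and put $W_n=U_n\circ F_n^{-1}$. These functions converge locally uniformly on $Z\setminus\{F\xi\}$ to $W=U\circ F^{-1}$.

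By \eqref{eq_change}, the $\si_0$-energy of $W_n$ is $r_n^{-Q}$ times the $\si$-energy of $u$ on the corresponding set. The same is true of their perturbations. Since $x$ is good for $\si$, the sequence $(W_n)$ is asymptotically harmonic on $Z\setminus\{F\xi\}$. By Lemma \ref{lem_strong}, $dW_n\to dW$ strongly in $L^Q_{loc}$.

Let $\varphi\ge0$ be continuous and not identically zero, with compact support in $Z\setminus\{\xi\}$. Since $x$ is a Lebesgue point of both $\si(du)^Q$ and $|du|^Q$,
\begin{align*}
\int(\varphi\circ F_n^{-1})\,|dW_n|^Q
&=r_n^{-Q}\int(\varphi\circ g_n)\,\si(du)^Q\\
&=t^Q\,r_n^{-Q}\int(\varphi\circ g_n)\,|du|^Q+o(1)\\
&=t^Q\int\varphi\,|dU_n|^Q+o(1).
\end{align*}
Letting $n\to\infty$ gives
\[
\int\varphi\,(F^\sharp\si_0)(dU)^Q=t^Q\int\varphi\,|dU|^Q.
\]
The integral on the right is positive, so $F^\sharp\si_0\ne\si_0$.
\end{proof}

\section{Transitivity on directions}\label{sec_transitive}

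For $g\in G$, the map $g^*$ is a similarity of the Euclidean fibers. Conjugation by $g^*$ therefore preserves self-adjoint operators.

\begin{definition}
An \emph{invariant family} is a measurable assignment of a nonempty compact set $S(x)$ of self-adjoint operators on $T^*_xZ$ to almost every $x$, such that
\[
S(x)=g^*\,S(gx)\,(g^*)^{-1}\qquad\text{for all }g\in G.
\]
\end{definition}

\begin{theorem}\label{thm_transitive}
Let $S$ be an invariant family. There are an integer $d\ge1$ and a compact set $S_0$ of self-adjoint operators on $\R^d$ such that $(T^*_xZ,S(x))$ is isometric to $(\R^d,S_0)$ for almost every $x$. Moreover, the group
\[
\mathsf H=\{M\in\mathrm O(d)\mid MS_0M^{-1}=S_0\}
\]
acts transitively on the lines through the origin of $\R^d$.
\end{theorem}

For a map $U\colon O\to\R^d$ with components in $\D(O)$, we regard $dU(y)$ as the linear map $\R^d\to T^*_yZ$ that sends $e$ to $d(e\cdot U)(y)$. We first construct a global chart adapted to $S$.

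\begin{lemma}\label{lem_chart}
There are $d$ and $S_0$ as above, a point $\xi\in Z$, and a continuous map $U\colon Z\setminus\{\xi\}\to\R^d$ such that:
\begin{enumerate}
\item The function $e\cdot U$ is harmonic for every $e\in\R^d$.
\item For almost every $y$, the map $dU(y)$ is a similarity of $\R^d$ onto $T^*_yZ$, and $dU(y)^{-1}S(y)\,dU(y)=S_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \ref{L2}, there are a set $A$ of positive measure and a map $u=(u_1,\dots,u_d)$ with components in $\LL$, such that $du(y)$ is an isomorphism for all $y\in A$. On $A$, consider the Gram matrix of $du(y)$ and the compact set $du(y)^{-1}S(y)\,du(y)$. Both are measurable functions of $y$ with values in separable metric spaces. Choose a density point $x\in A$ that is good for $\si_0$ and at which both functions are approximately continuous.

Apply Proposition \ref{prop_function} to get $U_n\to U$. Every rational combination of the components of $U$ is harmonic. By passing to the limit in \eqref{eq_EL}, so is every real combination. Also, $dU(y)\ne0$ almost everywhere. Compose $u$, $U_n$ and $U$ with one linear automorphism of $\R^d$, so that $du(x)$ becomes an isometry. Put $S_0=du(x)^{-1}S(x)\,du(x)$.

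We have
\[
dU_n(y)=r_n^{-1}\,(g_n^{-1})^*\,du(g_n^{-1}y).
\]
Here $(g_n^{-1})^*$ is a similarity which conjugates $S(g_n^{-1}y)$ to $S(y)$. Approximate continuity at $x$ and Lemma \ref{lem_zoom}(3) give three conclusions:
\begin{itemize}
\item $dU_n(y)$ is an isomorphism outside a set whose measure tends to $0$.
\item Its Gram matrix, rescaled to have trace $d$, tends to the identity in measure.
\item $dU_n(y)^{-1}S(y)\,dU_n(y)$ tends to $S_0$ in measure.
\end{itemize}
Along a subsequence all of this holds almost everywhere, and in addition $dU_n(y)\to dU(y)$. Since $dU(y)\ne0$, statement (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_transitive}]
The first assertion follows from Lemma \ref{lem_chart}. For the second, suppose that there are unit vectors $e,e'\in\R^d$ with
\[
\kappa:=\max_{M\in\mathsf H}|e\cdot Me'|<1.
\]
We will derive a contradiction. Since $\mathsf H$ is compact, this proves the theorem.

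\emph{Step 1: two charts.} Let $U$ and $\xi$ be as in Lemma \ref{lem_chart}. Choose $g\in G$ with $\eta:=g\xi\ne\xi$, and put $V=U\circ g^{-1}$. Both $\si_0$ and $S$ are $G$-invariant, so $V$ satisfies the conclusions of Lemma \ref{lem_chart} on $Z\setminus\{\eta\}$, with the same set $S_0$. Hence $dU(y)^{-1}dV(y)$ is a positive multiple of an element of $\mathsf H$ for almost every $y$. Define
\[
P=e\cdot\bigl(U-U(\eta)\bigr),\qquad R=e'\cdot\bigl(V-V(\xi)\bigr).
\]
These functions are harmonic on $O=Z\setminus\{\xi,\eta\}$. Their differentials are nonzero almost everywhere, and
\begin{equation}\label{eq_angle}
|\langle dP,dR\rangle|\le\kappa\,|dP|\,|dR|.
\end{equation}
The zero sets of $P$ and $R$ are null by \ref{L1}. After changing the signs of $e$ and $e'$, we may therefore assume that the open set $O_+=\{y\in O\mid P(y)>0,\ R(y)>0\}$ is nonempty.

\emph{Step 2: the fold.} The function $P$ is continuous at $\eta$ and vanishes there. Likewise $R$ is continuous at $\xi$ and vanishes there. So for every $\tau>0$, the set
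\begin{equation}\label{eq_compact}
\{y\in O\mid P(y)\ge\tau,\ R(y)\ge\tau\}
\end{equation}
is a compact subset of $O_+$.

On the open positive quadrant, put $\Phi(p,r)=(1/p+1/r)^{-1}$. Since $\Phi(p,r)\le\min(p,r)$, the function $\Phi(P,R)$ attains a positive maximum $m$ at some point $y_0\in O_+$. Put $z_0=(P(y_0),R(y_0))$ and $(\alpha,\beta)=\nabla\Phi(z_0)$. Both $\alpha$ and $\beta$ are positive. Define
\[
\Psi(z)=\Phi(z)-|z-z_0|^2,\qquad w=\Psi(P,R)\quad\text{on }O_+.
\]
For $0<\tau<m$, the set $O_\tau=\{w>\tau\}$ is open, contains $y_0$, and lies in the compact set \eqref{eq_compact}. Hence $v=\max(w-\tau,0)$, extended by zero, belongs to $\D_c(O)$.

On $O_\tau$ we have $|(P,R)-z_0|^2<m-\tau$. Put $a=\alpha\,dP$ and $b=\beta\,dR$. Since $\nabla\Psi(z_0)=(\alpha,\beta)$, the chain rule gives
\begin{equation}\label{eq_error}
|dv-(a+b)|\le\delta(\tau)\,(|a|+|b|)\quad\text{on }O_\tau,
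\end{equation}
where $\delta(\tau)\to0$ as $\tau\to m$. Outside $O_\tau$ we have $dv=0$ almost everywhere.

\emph{Step 3: the Euler--Lagrange equations.} Apply \eqref{eq_EL} to $\alpha P$ and to $\beta R$, with the test function $v$, and add the results:
\begin{equation}\label{eq_zero}
\int_{O_\tau}\bigl\langle|a|^{Q-2}a+|b|^{Q-2}b,\ dv\bigr\rangle\,d\mu=0.
\end{equation}
Young's inequality gives $|a|^{Q-1}|b|+|b|^{Q-1}|a|\le|a|^Q+|b|^Q$. Together with \eqref{eq_angle}, this yields
\[
\bigl\langle|a|^{Q-2}a+|b|^{Q-2}b,\ a+b\bigr\rangle\ge(1-\kappa)\,(|a|^Q+|b|^Q).
\]
By \eqref{eq_error}, the integral in \eqref{eq_zero} is therefore at least
\[
\bigl(1-\kappa-2\delta(\tau)\bigr)\int_{O_\tau}(|a|^Q+|b|^Q)\,d\mu.
\]
This is positive when $\tau$ is close to $m$, because $O_\tau$ is open and nonempty and $a\ne0$ almost everywhere. This contradicts \eqref{eq_zero}.
\end{proof}

For a structure $\si$, let $B_\si$ be the positive operator defined by $\si(\omega)^2=\langle B_\si\omega,\omega\rangle$. For $g\in G$ we have
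\begin{equation}\label{eq_conjugate}
B_{g^\sharp\si}(x)=g^*\,B_\si(gx)\,(g^*)^{-1}.
\end{equation}

\begin{corollary}\label{cor_finite}
An invariant family of finite sets is almost everywhere equal to a fixed finite set of scalars. In particular, every $G$-invariant structure is a constant multiple of $\si_0$.
\end{corollary}

\begin{proof}
The identity component $\mathsf H^0$ has finite index in $\mathsf H$. So it has finitely many orbits in the projective space of $\R^d$, and they are closed. Projective space is connected, so $\mathsf H^0$ is transitive on it.

Since $S_0$ is finite, $\mathsf H^0$ commutes with each member of $S_0$ and preserves its eigenspaces. Each member of $S_0$ is therefore a scalar. For the last assertion, take $S=\{B_\si\}$ and use \eqref{eq_conjugate}.
\end{proof}

Taking $S(x)$ to be a set of orthogonal projections gives the statement about subspaces made in the introduction.

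\section{Nearly conformal maps}\label{sec_gap}

Throughout this section we assume that $\C$ is totally disconnected. By van Dantzig's theorem it has a compact open subgroup $\mathsf K$. Choose a compact symmetric generating set $\Sigma$ of $\C$ with $\mathsf K\subset\Sigma=\mathsf K\Sigma\mathsf K$.

Let $X$ be the graph with vertex set $\C/\mathsf K$, in which distinct vertices $h\mathsf K$ and $hs\mathsf K$ are joined whenever $s\in\Sigma$. It is connected and locally finite, and both $\C$ and $G$ act on it geometrically. As in the proof of Proposition \ref{prop_dichotomy}, $\partial X$ is identified with $Z$ equivariantly under $\C$.

\begin{lemma}\label{lem_stable}
Let $\N$ be a neighborhood of the identity in $\homeo(Z)$. There is $\eps>0$ such that every $(1+\eps)$-conformal map belongs to $\C\N$.
\end{lemma}

\begin{proof}
Suppose that $f_n$ is $(1+1/n)$-conformal and $f_n\notin\C\N$. The sequence is uniform, and we may normalize it by postcomposing with elements of $G$. A subsequence converges to a map $f$, which is conformal by Lemma \ref{lem_limit}. Then $f_n\in f\N$ for large $n$ in the subsequence, a contradiction.
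\end{proof}

\begin{proposition}\label{prop_gap}
There is $\eps>0$ such that every $(1+\eps)$-conformal map is conformal.
\end{proposition}

\begin{proof}
Choose a symmetric neighborhood $\N$ of the identity in $\homeo(Z)$ such that $\N\N\cap\C\subset\mathsf K$. We also require that $\N$ carries a fixed triple $\tau$ into a compact subset of $\tri(Z)$. Since $\Sigma$ is compact, there is a smaller symmetric neighborhood $\N_1$ with $s^{-1}\N_1s\subset\N$ for all $s\in\Sigma$. Take $\eps$ from Lemma \ref{lem_stable}, applied to $\N_1$, and let $f$ be $(1+\eps)$-conformal.

\emph{Step 1: $f$ induces an automorphism of $X$.} For $h\in\C$, the map $fh$ is $(1+\eps)$-conformal. So
\[
fh=h'k\qquad\text{with }h'\in\C,\ k\in\N_1.
\]
The condition $fh\in h'\N$ determines the coset $h'\mathsf K$, because $\N\N\cap\C\subset\mathsf K$. For $s\in\Sigma$ we have
\[
fhs=h's\,(s^{-1}ks)\in h's\,\N.
\]
Taking $s\in\mathsf K$ shows that $\hat f(h\mathsf K)=h'\mathsf K$ is a well defined map on vertices. Taking a general $s\in\Sigma$ shows that $\hat f$ sends edges to edges.

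The same construction applies to $f^{-1}$. Since $f^{-1}h'=hk^{-1}$, it produces the inverse of $\hat f$. Thus $\hat f$ is an automorphism of $X$.

\emph{Step 2: the boundary map of $\hat f$ is $f$.} Let $h_n\mathsf K\to z\in Z$, and write $fh_n=h_n'k_n$ as above. By \ref{B3}, $h_n\tau\to z$. Hence
\[
h_n'(k_n\tau)=f(h_n\tau)\longrightarrow f(z).
\]
The triples $k_n\tau$ form a precompact sequence, so $h_n'\mathsf K\to f(z)$, again by \ref{B3}.

\emph{Step 3: conclusion.} Every element of the subgroup of $\qm(Z)$ generated by $G$ and $f$ is now the boundary map of an automorphism of $X$. This subgroup is therefore uniform. It is countable, so it preserves a structure $\si$ by Lemma \ref{lem_invariant}. By Corollary \ref{cor_finite}, $\si$ is a constant multiple of $\si_0$. Hence $f$ is conformal.
\end{proof}

\begin{corollary}\label{cor_pointwise}
Let $\eps$ be as in Proposition \ref{prop_gap}, and let $f\in\qm(Z)$. For almost every $x$, either $K_f(x)=1$ or $K_f(x)>1+\eps$.
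\end{corollary}

\begin{proof}
Otherwise the set $\{1<K_f\le1+\eps\}$ has positive measure. Apply Proposition \ref{prop_map} at a suitable density point of this set. The resulting map is $(1+\eps)$-conformal but not conformal, contrary to Proposition \ref{prop_gap}.
\end{proof}

\section{Proofs of the main results}\label{sec_proof}

\begin{theorem}\label{thm_conformal}
If $\C$ is totally disconnected, then $\qm(Z)=\C$.
\end{theorem}

\begin{proof}
Let $f\in\qm(Z)$. For $g\in G$ put $\si_g=(fg)^\sharp\si_0$, and define
\[
S(x)=\{B_{\si_g}(x)\mid g\in G\}.
\]
The maps $fg$ form a uniform set. By \eqref{eq_qc}, $S(x)$ therefore lies in a compact set of positive definite operators for almost every $x$.

For $g,g'\in G$ we have
\[
\si_g=(fg')^\sharp\bigl((fg(fg')^{-1})^\sharp\si_0\bigr).
\]
So the bi-Lipschitz constant between the norms $\si_g$ and $\si_{g'}$ at $x$ equals the distortion of $fg(fg')^{-1}$ at $fg'x$. By Corollary \ref{cor_pointwise}, this constant is either $1$ or greater than $1+\eps$. Since $G$ is countable, this holds for all pairs $g,g'$ at almost every $x$. Hence $S(x)$ is finite almost everywhere.

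We have $h^\sharp\si_g=\si_{gh}$ for $h\in G$, so $S$ is an invariant family by \eqref{eq_conjugate}. Corollary \ref{cor_finite} now shows that $f^\sharp\si_0=c(x)\,\si_0$, where the function $c$ takes finitely many values.

Let $c_0$ be a value taken on a set of positive measure. Apply Proposition \ref{prop_map}(1) at a density point of that set, with $a=b=c_0$. We obtain $F\in\qm(Z)$ with $F^\sharp\si_0=c_0\si_0$. By Lemma \ref{lem_scalar}, $c_0=1$. Thus $f$ is conformal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
If $\C$ is not totally disconnected, then Proposition \ref{prop_dichotomy} gives a geometric action on a rank one symmetric space. Its dimension is at least $3$ because $Q>1$. This is case (a).

If $\C$ is totally disconnected, then $\qi(G)\cong\qm(Z)=\C$ by \ref{B1} and Theorem \ref{thm_conformal}. This group acts geometrically on the graph $X$ of Section \ref{sec_gap}. An $(L,A)$-quasi-isometry of $X$ has the same boundary map as some element of $\C$. Every vertex of $X$ is uniformly close to the center of an ideal triangle. By the Morse lemma, the two maps are within distance $D(L,A)$ of each other. This is case (b).

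Finally, $\qi(G)$ is uniform in case (b). By \cite{Pan} it is also uniform for quaternionic hyperbolic spaces and for the Cayley plane.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_model}]
In case (a), let $X$ be the symmetric space and apply \cite{Sul,Tuk,Chow,Pan}.

In case (b), let $X$ be the graph. A quasi-action of a group $H$ on $G$ may be transported to $X$. It induces a homomorphism $H\to\qm(Z)=\C$, and hence an action of $H$ on $X$ by automorphisms. By Theorem \ref{thm_main}(b), this action is at uniformly bounded distance from the quasi-action.

If $H$ is finitely generated and quasi-isometric to $G$, apply this to the quasi-action given by left translation on $H$. That quasi-action is proper and cobounded, so the resulting action on $X$ is geometric. Conversely, a group acting geometrically on $X$ is quasi-isometric to $G$ by the \v Svarc--Milnor lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_invariants}]
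By Theorem \ref{thm_model}, the quotients of $G$ and $H$ by finite normal subgroups are uniform lattices in the second countable locally compact group $\operatorname{Isom}(X)$. So $G$ and $H$ are measure equivalent, and their $\ell^2$-Betti numbers are proportional \cite{Gab}.

Property (T) and the Haagerup property pass in both directions between a locally compact group and its lattices, and they are unaffected by finite kernels \cite{BHV,CCJJV}. Finally, a group that acts properly on a $\cat(0)$ cube complex has the Haagerup property \cite{NR,CCJJV}, and an infinite group cannot have both properties.
\end{proof}

\begin{thebibliography}{CCMT15}

\bibitem[BHV08]{BHV}
B.~Bekka, P.~de~la Harpe, and A.~Valette.
\newblock {\em Kazhdan's property (T)}.
\newblock Cambridge University Press, 2008.

\bibitem[BK02]{BK02}
M.~Bonk and B.~Kleiner.
\newblock Quasisymmetric parametrizations of two-dimensional metric spheres.
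\newblock {\em Invent. Math.}, 150:127--183, 2002.

\bibitem[BK05]{BK05}
M.~Bonk and B.~Kleiner.
\newblock Conformal dimension and Gromov hyperbolic groups with 2-sphere boundary.
\newblock {\em Geom. Topol.}, 9:219--246, 2005.

\bibitem[BoK13]{BouK}
M.~Bourdon and B.~Kleiner.
\newblock Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups.
\newblock {\em Groups Geom. Dyn.}, 7:39--107, 2013.

\bibitem[BP99]{BP99}
M.~Bourdon and H.~Pajot.
\newblock Poincar\'e inequalities and quasiconformal structure on the boundary of some hyperbolic buildings.
\newblock {\em Proc. Amer. Math. Soc.}, 127:2315--2324, 1999.

\bibitem[BP00]{BP00}
M.~Bourdon and H.~Pajot.
\newblock Rigidity of quasi-isometries for some hyperbolic buildings.
\newblock {\em Comment. Math. Helv.}, 75:701--736, 2000.

\bibitem[BP03]{BP03}
M.~Bourdon and H.~Pajot.
\newblock Cohomologie $\ell_p$ et espaces de Besov.
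\newblock {\em J. Reine Angew. Math.}, 558:85--108, 2003.

\bibitem[CCMT15]{CCMT}
P.-E. Caprace, Y.~Cornulier, N.~Monod, and R.~Tessera.
\newblock Amenable hyperbolic groups.
\newblock {\em J. Eur. Math. Soc.}, 17:2903--2947, 2015.

\bibitem[CM17]{CM}
C.~H. Cashen and A.~Martin.
\newblock Quasi-isometries between groups with two-ended splittings.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 162:249--291, 2017.

\bibitem[Che99]{Ch}
J.~Cheeger.
\newblock Differentiability of Lipschitz functions on metric measure spaces.
\newblock {\em Geom. Funct. Anal.}, 9:428--517, 1999.

\bibitem[CCJ+01]{CCJJV}
P.-A. Cherix, M.~Cowling, P.~Jolissaint, P.~Julg, and A.~Valette.
\newblock {\em Groups with the Haagerup property}.
\newblock Birkh\"auser, 2001.

\bibitem[Cho96]{Chow}
R.~Chow.
\newblock Groups quasi-isometric to complex hyperbolic space.
\newblock {\em Trans. Amer. Math. Soc.}, 348:1757--1769, 1996.

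\bibitem[FG22]{FFG}
F.~Fournier-Facio and A.~Genevois.
\newblock No quasi-isometric rigidity for proper actions on CAT(0) cube complexes.
\newblock arXiv:2208.07102.

\bibitem[Gab02]{Gab}
D.~Gaboriau.
\newblock Invariants $\ell^2$ de relations d'\'equivalence et de groupes.
\newblock {\em Publ. Math. IH\'ES}, 95:93--150, 2002.

\bibitem[HeK98]{HeK}
J.~Heinonen and P.~Koskela.
\newblock Quasiconformal maps in metric spaces with controlled geometry.
\newblock {\em Acta Math.}, 181:1--61, 1998.

\bibitem[HKST01]{HKST01}
J.~Heinonen, P.~Koskela, N.~Shanmugalingam, and J.~T. Tyson.
\newblock Sobolev classes of Banach space-valued functions and quasiconformal mappings.
\newblock {\em J. Anal. Math.}, 85:87--139, 2001.

\bibitem[HKST15]{HKST15}
J.~Heinonen, P.~Koskela, N.~Shanmugalingam, and J.~T. Tyson.
\newblock {\em Sobolev spaces on metric measure spaces}.
\newblock Cambridge University Press, 2015.

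\bibitem[HuK18]{HuK}
J.~Huang and B.~Kleiner.
\newblock Groups quasi-isometric to right-angled Artin groups.
\newblock {\em Duke Math. J.}, 167:537--602, 2018. arXiv:1601.00946.

\bibitem[KK00]{KK}
M.~Kapovich and B.~Kleiner.
\newblock Hyperbolic groups with low-dimensional boundary.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup.}, 33:647--669, 2000.

\bibitem[KZ08]{KZ}
S.~Keith and X.~Zhong.
\newblock The Poincar\'e inequality is an open ended condition.
\newblock {\em Ann. of Math.}, 167:575--599, 2008.

\bibitem[Kle06]{K}
B.~Kleiner.
\newblock The asymptotic geometry of negatively curved spaces: uniformization, geometrization and rigidity.
\newblock In {\em International Congress of Mathematicians, Vol. II}, pages 743--768. Eur. Math. Soc., 2006.

\bibitem[MSW03]{MSW}
L.~Mosher, M.~Sageev, and K.~Whyte.
\newblock Quasi-actions on trees I. Bounded valence.
\newblock {\em Ann. of Math.}, 158:115--164, 2003.

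\bibitem[NR97]{NR}
G.~Niblo and L.~Reeves.
\newblock Groups acting on CAT(0) cube complexes.
\newblock {\em Geom. Topol.}, 1:1--7, 1997.

\bibitem[Pan89]{Pan}
P.~Pansu.
\newblock M\'etriques de Carnot-Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un.
\newblock {\em Ann. of Math.}, 129:1--60, 1989.

\bibitem[Pau96]{Pau}
F.~Paulin.
\newblock Un groupe hyperbolique est d\'etermin\'e par son bord.
\newblock {\em J. London Math. Soc.}, 54:50--74, 1996.

\bibitem[SW19]{SW}
E.~Stark and D.~J. Woodhouse.
\newblock Quasi-isometric groups with no common model geometry.
\newblock {\em J. London Math. Soc.}, 99:853--871, 2019.

\bibitem[Sul81]{Sul}
D.~Sullivan.
\newblock On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions.
\newblock In {\em Riemann surfaces and related topics}, Ann. of Math. Stud. 97, pages 465--496. Princeton Univ. Press, 1981.

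\bibitem[Tuk86]{Tuk}
P.~Tukia.
\newblock On quasiconformal groups.
\newblock {\em J. Analyse Math.}, 46:318--346, 1986.

\bibitem[V\"ai85]{Vai}
J.~V\"ais\"al\"a.
\newblock Quasim\"obius maps.
\newblock {\em J. Analyse Math.}, 44:218--234, 1984/85.

\bibitem[Xie06]{Xie}
X.~Xie.
\newblock Quasi-isometric rigidity of Fuchsian buildings.
\newblock {\em Topology}, 45:101--169, 2006.

\end{thebibliography}

\end{document}
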